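\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\G}{\mathbf G}
\newcommand{\A}{\mathbf A}
\newcommand{\M}{\mathbf M}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\df}{def}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{Common zeros of $p$-adic abelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

A $p$-adic abelian integral, in the sense of Coleman \cite{C1}, Zarhin \cite{Z} and Colmez \cite{Cz}, is only locally analytic and may have infinitely many zeros in one residue disc. We prove that these integrals nevertheless obey the dimension count of algebraic geometry. \emph{On a smooth $d$-dimensional variety over $\overline\Q_p$, the common zeros in $\C_p$ of $d+1$ linearly independent integrals of the first or third kind are not Zariski dense. For integrals of arbitrary closed $1$-forms, the same is true in every bounded set} (Theorem \ref{main}). Nothing is assumed about $p$, the reduction of the variety, or the ramification of the zeros. We deduce a Manin--Mumford theorem for $p$-adic analytic subgroups, a Tate--Voloch theorem for integrals, and a finiteness statement of Schanuel type.

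For the full set of invariant forms on a semiabelian variety, the assertion contains the Manin--Mumford theorem \cite{R}, \cite{Hi}, which Coleman \cite{C1}, \cite{C2} and Buium \cite{Bu} studied $p$-adically for curves. See \cite{Se} for analytic versions. With fewer integrals the zeros need not be torsion. Those in a fixed $p$-adic field are controlled by Ax's theorem \cite{A2}, and this underlies Chabauty's method in higher dimension \cite{D}, \cite{Ha}. See also \cite{CP} for explicit bounds and \cite{DS} for unramified points. The difficulty here is to treat all extensions of $\Q_p$ at once.

Our tool is Zarhin's logarithm map, expanded in powers of an Eisenstein polynomial. We use neither the Manin--Mumford theorem nor the Mordell--Lang theorem. The division into bounded and unbounded different follows \cite{CG}, and the derivation used in the unbounded case goes back to \cite{F2}. The use of a polynomial in Frobenius is borrowed from \cite{Hr}, \cite{Sc}.

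\section{Integrals and limit points}

Let $k$ be the algebraic closure of $\Q_p$ in $\C_p$, and let $|p|=1/p$. Varieties are irreducible and, unless otherwise stated, defined over $k$. Zariski closures of sets of $\C_p$-points are also taken over $k$. We write $K$ for a finite extension of $\Q_p$, $q$ for the order of its residue field, and $\Gamma=\Gal(k/K)$. We enlarge $K$ when necessary, so that the finitely many objects under discussion are defined over it. Fix a branch of the logarithm with $\log p\in K$.

For a connected commutative algebraic group $G$, Zarhin \cite[Sect.~1]{Z} constructs a homomorphism $\log:G(\C_p)\to\Lie(G)\otimes\C_p$. It is functorial, Galois equivariant, and given near $0$ by the usual series. An \emph{integral} on a smooth variety $X$ is a function
$$I=\omega(\log f)+c:\ X(\C_p)\to\C_p,$$
where $f:X\to G$ is a morphism, $\omega$ is an invariant form and $c\in k$. Then $dI=f^*\omega$. Integrals form a $k$-vector space which contains the regular functions and is stable under pull-back. Every closed regular $1$-form is the differential of an integral, which is unique up to a constant in $k$ (\cite[Sect.~4]{Z}, \cite{Cz}).

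A subset of $X(\C_p)$ is \emph{bounded} if it is a finite union of sets, each lying in an affine open subset whose regular functions are bounded on it. Preimages of bounded sets under proper maps are bounded. In particular, $X(\C_p)$ is bounded if $X$ is proper.

Fix an ultrafilter on a set of indices $i$. Limits, the symbol $O(1)$ and the words ``almost all'' refer to it. Bounded families in $\C_p$, up to equality for almost all $i$, form a henselian valuation ring $\cO$. Its maximal ideal consists of the families tending to $0$. Its residue field $\M\supset\C_p$ is complete and algebraically closed. A bounded family $x_i\in X(\C_p)$ is a point of $X(\cO)$, and so has a \emph{limit} $P\in X(\M)$. Families $\sigma=(\sigma_i)$ in $\Gamma$ act on $\M$.

If $X$ is smooth, every $P\in X(\M)$ is a limit, by Hensel's lemma. Likewise, let $F_i$ be finite extensions of $K$, and let $\F\subset\M$ be the field of limits of their elements. Then every point of $X(\F)$ is a limit of points of $X(F_i)$.

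An integral $I$ \emph{vanishes at} $P$ if $I(x_i)\to0$ for a family with limit $P$. The choice of family does not matter, since $\log$ is continuous at $0$. Put $\Omega=\Omega^1_{\M/k}$ and
$$\cN=\{P^*dI:\ I\text{ is an integral on some smooth }X\text{ and vanishes at }P\in X(\M)\}.$$
Taking products, we see that $\cN$ is a $k$-subspace of $\Omega$. Suppose that $\eta\in\cN$ is defined over a finitely generated subfield $L\subset\M$. Then $\eta$ is the differential of an integral on a smooth model of $L$ which vanishes at the tautological $\M$-point. Indeed, choose a primitive there and compare it with the given one on a variety mapping to both. In particular, \emph{$\cN$ contains no non-zero exact form}: if $g+c$ vanishes at a generic point, then $g$ is constant.

For a finite-dimensional $k$-subspace $V\subset\Omega$, let $\df V$ be the dimension of the kernel of $V\otimes_k\M\to\Omega$. We call $V$ \emph{free} if $\df V=0$. For $V'\subset V$ we have
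$$\df V'\le\df V\le\df V'+\dim V/V'.$$

\begin{lemma}\label{model}
Let $G$ be a connected commutative group and $B\subset G(\C_p)$ a bounded set. After enlarging $K$, there are a smooth commutative $O_K$-model $\cG$ of $G$, of finite type, and a rigid analytic homomorphism $\tau:\G_m^s\to G$ over $K$ with the following properties.
\begin{enumerate}
\item $\tau$ maps units into $\cG(O_{\C_p})$, and principal units into the kernel $\hat G$ of reduction.
\item If $F/K$ is finite with uniformizer $\pi$, every $x\in B\cap G(F)$ equals $\tau(\pi^\nu)+x_0$, with $\nu\in\Z^s$ and $x_0\in\cG(O_F)$. The coordinates of $\pi^{\pm\nu}$ are bounded independently of $F$ and $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $G$ is an extension of an abelian variety $A$ with split semistable reduction by $\G_m^l\times U$, where $U$ is a vector group. Let $\cA$ be the identity component of the N\'eron model of $A$. Raynaud's uniformization \cite{BL} gives $\tau_A:\G_m^{s-l}\to A$ satisfying the lemma for $A$ and $\cA$.

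The pull-back of $G$ under $\tau_A$ is a split analytic extension. Indeed, torsors under $\G_m$ and $\G_a$ on an analytic torus are trivial \cite[Sect.~6.3]{FP}. For $\G_m$, a normalized section is a homomorphism, because invertible functions on a torus are constants times characters. For $\G_a$, a $2$-cocycle is the coboundary of its constant term in the second variable. So $\tau_A$ lifts to $G$. Let $\tau$ be the sum of this lift and the inclusion of $\G_m^l$.

The identity component of the N\'eron model of $G/U$ is an extension of $\cA$ by $\G_m^l$ \cite[Sect.~10.1]{BLR}. Clearing denominators, we extend $G$ to an extension $\cG$ of this scheme by any sufficiently large lattice in $U$.

For $x\in B\cap G(F)$, decompose its image in $A$ and lift the two terms. The remainder lies in a fixed bounded subset of $\G_m^l\times U$. This gives (2) for a large lattice. The image of the units under $\tau$ is a bounded group mapping into $\cA$, so it too lies in $\cG$ for a large lattice. The principal units reduce to a divisible $p$-primary subgroup of the product of a torus and a vector group over $\overline\F_p$. Such a subgroup is trivial.
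\end{proof}

Choose coordinates $t=(t_1,t_2,\ldots)$ on the formal group of $\cG$. Put $\|z\|=\max|t_j(z)|$ for $z\in\hat G$, and $\|z\|=1$ otherwise. For an invariant form $\omega$ over $K$, the function $\omega(\log z)$ on $\hat G$ is a power series $f_\omega\in K[[t]]$. Its partial derivatives have bounded coefficients.

Choose also $Q\in\Z[X]$, with $Q(0)\ne0$, which kills the Frobenius endomorphism of the special fibre of $\cG\times\G_m$. One may take $p$ times the characteristic polynomial of Frobenius on the semiabelian quotient.

\section{Closed forms}

All fields in this section have characteristic $0$. We write $L_\partial$ for the Lie derivative. If $\eta$ is closed, then $L_\partial\eta=d(\eta(\partial))$. The first lemma is due to Ax \cite{A2}.

\begin{lemma}\label{ax}
Let $\mathcal D$ be a set of derivations of a field $\cF$, with field of constants $C$.
\begin{enumerate}
\item A $\mathcal D$-stable subspace of $\cF^n$ is spanned by vectors in $C^n$.
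\item If closed forms $\theta_j\in\Omega^1_{\cF/C}$ vanish on $\mathcal D$, the $\cF$-linear relations among them are spanned by $C$-linear ones.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), differentiate the reduced echelon basis. In (2) we have $L_\partial\theta_j=0$ for $\partial\in\mathcal D$, so the space of relations is $\mathcal D$-stable.
\end{proof}

\begin{lemma}\label{exact}
Let $k\subset C\subset\cF$, with $C$ algebraically closed.
\begin{enumerate}
\item Let $\eta_j\in\Omega^1_{\cF/k}$ be closed. The space of $(c_j)\in C^n$ such that $\sum c_j\eta_j$ is exact in $\Omega^1_{\cF/C}$ is defined over $k$.
\item Let $Z$ be a subvariety of a commutative group $G$ over $C$, and let $G_Z$ be the subgroup generated by $Z-Z$. If an invariant form $\omega$ is the differential of a rational function on $Z$, then $\omega|_{G_Z}$ is the differential of a homomorphism $G_Z\to\G_a$.
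\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend a $k$-derivation $\partial$ of $C$ to $\cF$. Then $L_\partial$ acts on $\Omega^1_{\cF/C}$ and preserves exact forms, and each $L_\partial\eta_j$ is exact. So our space is stable under $\partial$, and Lemma \ref{ax}(1) applies.

(2) For large $n$ the alternating sum $Z^{2n}\to G_Z$ is surjective, and the pull-back of $\omega$ is exact. Taking a trace along a multisection gives $\omega|_{G_Z}=d\chi$ with $\chi$ rational. Every translation changes $\chi$ by a constant. Hence $\chi$ is regular and $\chi-\chi(0)$ is a homomorphism.
\end{proof}

Let $S$ be a complete Noetherian local domain containing $K$, whose residue field is finitely generated, of transcendence degree $m$ over $K$. A $K$-derivation of $\Frac S$ is \emph{continuous} if it maps $S$ into a finitely generated $S$-submodule.

\begin{lemma}\label{formal}
Let $X$ be a variety defined over $K$, with $K(X)\subset\Frac S$. Let $\eta_1,\ldots,\eta_n$ be closed rational $1$-forms on $X$ over $K$, linearly independent over $k$, which vanish on all continuous derivations. Then they are linearly independent over $k(X)$. If $S\cap K(X)$ is dense in $S$, then $n\le\dim X-m-\dim S$.
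\end{lemma}

\begin{proof}
By Cohen's theorem, $S$ is finite over a power series ring over its residue field. Differentiation of the variables and of the coefficients gives $m+\dim S$ independent continuous derivations, whose common constants are algebraic over $K$. Now apply Lemma \ref{ax}(2). Under the density hypothesis, these derivations remain independent on $K(X)$.
\end{proof}

Suppose now that closed forms $\eta_0,\ldots,\eta_d\in\Omega$ are a basis of a minimal non-free subspace. Then $\eta_1,\ldots,\eta_d$ are independent over $\M$, and minimality gives
\begin{equation}\label{rel}
\eta_0=\sum_{j=1}^d f_j\eta_j,\qquad 1,f_1,\ldots,f_d\ \text{ linearly independent over }k.
\end{equation}

\begin{lemma}\label{descent}
There is a finitely generated subfield $L\subset\M$ such that $\eta_1,\ldots,\eta_d$ is a basis of $\Omega^1_{L/k}$, and $L$ is generated over $k$ by the $f_j$ and their iterated derivatives under the dual derivations $\partial_1,\ldots,\partial_d$.
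\end{lemma}

\begin{proof}
Consider the field of those $g\in\M$ for which $dg$ has the form $\sum\partial_j(g)\eta_j$. If $\sum g_j\eta_j$ is closed, then $\sum dg_j\wedge\eta_j=0$. By Cartan's lemma the $g_j$ lie in this field and $\partial_lg_j=\partial_jg_l$. Thus the field contains the $f_j$, and the $\partial_j$ are commuting derivations of it, with constants $k$.

Let $L$ be generated by the $f_j$ and their derivatives. It lies in any field of definition of the $\eta_j$, so it is finitely generated. It remains to show that the $\partial_j$ are linearly independent on $L$. Their space of relations is stable under the $\partial_l$. By Lemma \ref{ax}(1), it suffices to consider a relation $\sum c_j\partial_j=0$ with $c_j\in k$. Then $\partial_l\sum c_jf_j=\sum c_j\partial_jf_l=0$ for all $l$. So $\sum c_jf_j\in k$, and all $c_j$ vanish by \eqref{rel}.
\end{proof}

The next lemma is in the spirit of de Franchis's theorem.

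\begin{lemma}\label{finite}
Keep this notation, and let $V\subset\cN$ be finite-dimensional. Only finitely many $k$-embeddings $y:L\to\M$ satisfy $y_*\eta_j\in V$ for $0\le j\le d$.
\end{lemma}

\begin{proof}
Let $V$ be defined over a finitely generated field $L'$. Put $\alpha_j=y_*\eta_j$. The equations
$$\alpha_0=\sum_{j\ge1}y(f_j)\alpha_j,\qquad d(y(g))=\sum_{j\ge1}y(\partial_jg)\alpha_j$$
determine $y$ recursively from $\alpha=(\alpha_j)$, and show that $y(L)\subset L'$.

Suppose that there are infinitely many embeddings, and take a non-principal ultraproduct of them. With $k'$ the corresponding ultrapower of $k$, we obtain $\alpha\in(V\otimes k')^{d+1}$, not rational over $k$, and an embedding $y$ of $L$ in the ultrapower of $L'$. Carry out the same recursion in a fixed basis of $\Omega^1_{L'/k}$. It shows that $y(L)\subset L'k'$, and that $y_*\eta_j=\alpha_j$ in $\Omega^1_{L'k'/k'}$.

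Consider the pairs $(c,\beta)\in k'^{\,d+1}\oplus(V\otimes k')$ for which $\sum c_jy_*\eta_j-\beta$ is exact over $k'$. By Lemma \ref{exact}(1), they form a space defined over $k$. This space meets $V\otimes k'$ trivially. Otherwise it would contain a non-zero element of $V$, which by specialization would be exact over $k$. So the space is the graph of $\alpha$. Hence $\alpha$ is rational over $k$, a contradiction.
\end{proof}

\section{Logarithm maps and the different}

Let $F=F_i$ be a family of finite extensions of $K$. We usually omit the index. Let $F_0$ be the maximal unramified subextension, $\pi$ a uniformizer of $F$, and $r=|\pi|$. Write the minimal polynomial of $\pi$ over $F_0$ as
$$E(T)=T^e-a\,u(T),\qquad u\in1+TO_{F_0}[T],\quad \deg u<e.$$
Here $a$ is a uniformizer of $F_0$, so $|a|=r^e$ does not depend on $i$. Put
$$\partial=T\,\frac d{dT},\qquad \Delta=(\partial E)(\pi).$$
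We say that $F$ has \emph{bounded different} if $\Delta$ does not tend to $0$. The different of a compositum divides the product of the differents. So this property passes to composita of boundedly many conjugates of $F$.

Let $|\cdot|_s$ be the Gauss norm of radius $s$. If $f$ is an $F_0$-linear combination of $e$ consecutive powers of $T$, then $|f(\pi)|=|f|_r$. In particular $|\partial E|_r=|\Delta|$. By Weierstrass division, an analytic function over $F_0$ on $\{|E|\le\varepsilon\}$, where $\varepsilon\le|a|$, is uniquely of the form
$$\sum_{j\ge0}r_jE^j,\qquad r_j\in F_0[T],\quad\deg r_j<e,$$
and its supremum norm is $\max|r_j|_r\varepsilon^j$.

Let $x=\tau(\pi^\nu)+x_0$, with notation as in Lemma \ref{model}. By smoothness, $x_0$ lifts to a point $x_0(T)\in\cG(O_{F_0}[[T]])$. Choose any lift. For a fixed invariant form $\omega$ over $K$, put
$$x(T)=\tau(T^\nu)+x_0(T),\qquad\Lambda(T)=\omega(\log x(T)).$$

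\begin{lemma}\label{expand}
The function $\Lambda=\sum r_jE^j$ is analytic over $F_0$ on $\{|E|<|a|\}$, and $\partial\Lambda$ is a power series with bounded coefficients. Suppose that $\Lambda(\pi)=O(1)$. Then there is an integer $J$, independent of $i$, such that:
\begin{enumerate}
\item $|r_j|_r|\Delta|^j=O(1)$ for each fixed $j$;
\item $|r_j|_r|a|^j\le(j+1)\,O(|\Delta|^{-J})$, uniformly in $j$;
\item if $\nu=0$, then $|\Lambda|_r=O(|\Delta|^{-J})$.
\end{enumerate}
\end{lemma}

\begin{proof}
On principal units $v$ we have $\omega(\log\tau(v^\nu))=\alpha\log v$, with $\alpha\in K$ bounded. Since $T^e=au(1+E/au)$, we get
$$\Lambda=g+\beta\lambda,\qquad \lambda=\log(1+E/au),\qquad g=b+h+\beta\log u.$$
Here $\beta=\alpha/e$, $b\in F_0$ and $h=f_\omega(x_0(T)-x_0(0))$. Also $\partial\Lambda=\alpha+\partial h$. This proves the first sentence of the lemma.

Consequently $(\partial^m\Lambda)(\pi)=O(1)$ for each fixed $m\ge0$. All derivatives $\partial^lE$ with $l\ge1$ have norm $|\cdot|_r$ at most $|\Delta|$. Therefore
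$$|(\partial^m\Lambda)(\pi)-m!\,r_m(\pi)\Delta^m|\le\max_{j<m}|r_j|_r|\Delta|^j,$$
and (1) follows by induction.

Put $\mu=\max(1,|\beta|,|g|_r)$. Let $\varphi$ act on $F_0[[T]]$ by the Frobenius of $F_0/K$ and by $T\mapsto T^q$. The operator $Q(\varphi)$ sends the point $(x_0(T)-x_0(0),u(T))$ of $\cG\times\G_m$ to a point congruent to $0$ modulo $a$. So the coefficients of $Q(\varphi)(g-b)$ are $O(\max(1,|\beta|))$. For $s=r^{1/q}$ and $j\ge1$ we have $|\varphi^j(g-b)|_s\le|g-b|_r$. Since $Q(0)\ne0$, it follows that $|g|_s=O(\mu)$.

For $f=\sum f_jE^j$ as above, write $\langle f\rangle_j=|f_j|_r|a|^j$. Division by $E$ on the disc of radius $s$ gives a constant $c$ with
$$\langle g\rangle_j\le c\,\theta^j\mu,\qquad\theta=|a|^{1-1/q}<1.$$
The series for the logarithm gives $\langle\lambda\rangle_j\le j$, with equality when $j$ is a power of $p$.

We claim that $\mu=O(|\Delta|^{-J})$ for some $J$. This will prove (2) and (3). We may assume that $\mu\to\infty$. If $|\beta|/\mu$ has a positive limit, take for $J$ a large power of $p$. Then $\langle\Lambda\rangle_J=J|\beta|$. If $|\beta|/\mu\to0$, then $\mu=|g|_r=\langle g\rangle_J$ for some $J$ with $c\theta^J\ge1$. This $J$ is the same for almost all $i$, and $\langle\Lambda\rangle_J=\mu$. In both cases $\mu=O(\langle\Lambda\rangle_J)$, and (1) proves the claim.
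\end{proof}

\begin{lemma}\label{bounded}
Suppose that $F$ has bounded different, and let $z\in\hat G(F)$ be a family with limit $P$. Let $W$ be a space of invariant forms with $\omega(\log z)\to0$ for all $\omega\in W$. Then $P^*W$ is free.
\end{lemma}

\begin{proof}
Enlarge $K$ so that $W$ and the Zariski closure $Z$ of $P$ are defined over it. Let $K_0$ and $F_{00}$ be the maximal subfields of $K$ and $F$ unramified over $\Q_p$. Lift $z$ to a point $z(T)$ with coordinates in $TO_{F_{00}}[[T]]$. By Lemma \ref{expand}(3), $|f_\omega(z(T))|_r=O(1)$ for $\omega$ in a basis of $W$.

Write each $f_\omega$ as $\sum_{l<[K:K_0]}\varpi^lf_{\omega,l}$, where $\varpi$ is a uniformizer of $K$ and $f_{\omega,l}\in K_0[[t]]$. The powers $\varpi^l$ are an orthogonal basis of $F_0$ over $F_{00}$. Hence each $f=f_{\omega,l}$ satisfies $|f(z(T))|_r=O(1)$. After scaling $\omega$, the partial derivatives of $f$ are integral. Then
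\begin{equation}\label{covector}
f=\sum_{j\ge0}p^{-j}a_j^{p^j},\qquad a_j\in O_{K_0}[[t]],\quad a_j(0)=0.
\end{equation}
This is Fontaine's description by Witt covectors \cite{F1}. To prove it, work modulo terms of high degree. If $p^jf$ is integral, its reduction modulo $p$ is a $p^j$-th power. Subtract $p^{-j}a_j^{p^j}$, whose derivatives are integral, and decrease $j$. Compactness of $O_{K_0}[[t]]$ lets us pass to the limit in the degree.

Modulo $p$, the series $a_j(z(T))$ is either $T^{n_j}$ times a unit, or zero; in the latter case put $n_j=\infty$. Substituting such a representative for $a_j(z(T))$ changes $f(z(T))$ only by an integral series. The $j$-th term then has Gauss norm $p^jr^{n_jp^j}$, attained only in degree $n_jp^j$. Terms of equal norm attain it in different degrees, so they do not cancel. Thus $p^jr^{n_jp^j}\le c$, with $c$ independent of $i$ and $j$. It follows that
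$$|a_j(z)|\le\max\bigl(|p|,(cp^{-j})^{1/p^j}\bigr)<1\qquad\text{whenever }p^j>c.$$

Consider the ideal of $O_K[[t]]$ generated by these $a_j$, for all the $f_{\omega,l}$. It is generated by finitely many of them, say $g_1,\ldots,g_m$. Choose $N$, independent of $i$, with $|g_l(z)|^N\le|p|$ for all $l$. Put
$$R=O_K\langle s_1,\ldots,s_m\rangle[[t]]/(g_1^N-ps_1,\ldots,g_m^N-ps_m).$$
For $p^j>c$ we have $a_j^{mN}\in pR$. So \eqref{covector} converges $p$-adically in $R[1/p]$, and each $f_\omega$ defines an element of this ring.

Evaluation at the $z_i$, followed by passage to the limit, gives a homomorphism $R[1/p]\to\M$. Its kernel $\mathfrak q$ contains the $f_\omega$, and the fraction field of $R[1/p]/\mathfrak q$ contains $K(Z)$. Choose a maximal ideal containing $\mathfrak q$. Its residue field is finite over $K$, and it defines a point of $\hat G$ \cite[Lemma 7.1.9]{dJ}. Complete $R[1/p]/\mathfrak q$ at this ideal and divide by a minimal prime. We get a complete local domain $S$ containing $R[1/p]/\mathfrak q$. The Taylor series of the $f_\omega$ at this point are zero in $S$. Hence $W$ vanishes on the continuous derivations of $S$, and Lemma \ref{formal} applies to $W|_Z$.
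\end{proof}

\section{Integrals vanishing at a limit point}

We now prove that every finite-dimensional subspace of $\cN$ is free. Suppose that this fails. Choose a minimal non-free subspace of $\cN$, and let $\eta_j$, $f_j$ and $L$ be as in Lemma \ref{descent}. Note that $d\ge1$.

\step1 The $\eta_j$ are differentials of integrals on a model of $L$, which vanish at the tautological point. These integrals come from a single morphism to a connected commutative group $G$, and from a $(d+1)$-dimensional space $W$ of invariant forms. Since $\log:G(k)\to\Lie(G)$ is surjective, a translation removes the additive constants. Dividing by the largest connected subgroup on which $W$ vanishes, we may assume that this subgroup is trivial.

Write $\log_W$ for the composite of $\log$ with $\Lie(G)\to W^\vee$. Let $U$ be the maximal vector subgroup of $G$. The map $\log_W$ embeds $U$ in $W^\vee$, and we identify $U$ with its image.

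We have obtained a point $P\in G(\M)$ at which $\log_W$ vanishes, and a basis $\omega_j$ of $W$ with $P^*\omega_j=\eta_j$. Let $Y\subset G$ be the Zariski closure of $P$. Its function field lies in $L$, and contains the $f_j$ and their derivatives. So it equals $L$.

Apply Lemma \ref{model} to a bounded set containing almost all members of each family with limit $P$. The point $P$ is smooth on $Y$, and $W$ spans its cotangent space. By the inverse function theorem over $\M$, there is $\rho\in|k^*|$, $\rho<1$, such that for families $z\in G(\C_p)$
\begin{equation}\label{isolated}
\|z\|\le\rho,\quad\log_Wz\to0,\quad P+\lim z\in Y(\M)\quad\Longrightarrow\quad\|z\|\to0.
\end{equation}

\step2 We choose a good family $x_i$ with limit $P$. Start with any family, and put
$$\Gamma_i=\{\sigma\in\Gamma:\|\sigma x_i-x_i\|\le\rho\}.$$
This is an open subgroup. Let $F_i$ be its fixed field, and let $\F\subset\M$ be the field of limits. By \eqref{isolated}, every family $\sigma_i\in\Gamma_i$ fixes $P$.

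Ax's lemma \cite{A1} says that the distance from $b\in\C_p$ to $F_i$ is at most a constant, depending only on $p$, times $\sup_{\sigma\in\Gamma_i}|\sigma b-b|$. Applied to affine coordinates, it gives $P\in G(\F)$. So we may replace $x_i$ by a point of $G(F_i)$ with the same limit. This does not change $\Gamma_i$. Now
\begin{equation}\label{separated}
F_i=K(x_i),\quad\text{and distinct conjugates of $x_i$ are at distance $>\rho$.}
\end{equation}
We use the notation of Section 3 for $F=F_i$ and $x=x_i$.

\step3 In this step and the next we suppose that $\Delta\to0$, and derive a contradiction.

Let $\cB$ be the ring of families of analytic functions over $F_0$ which are uniformly bounded on $\{|E|\le\varepsilon\}$, for some fixed $\varepsilon<|a|$. It is stable under $\partial$. The map $f\mapsto\bar f=\lim f(\pi)$ sends $\cB$ onto $\F$. For $f=\sum f_jE^j\in\cB$ we have
$$|f(\pi)|=|f_0|_r,\qquad(\partial f)(\pi)=(\partial f_0)(\pi)+f_1(\pi)\Delta.$$
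Hence $\partial$ induces a $K$-derivation of $\F$. Similarly, for a family $t_i\in\C_p$ with $E(t_i)\to0$, the limit of $f(t_i)$ depends only on $\bar f$. This defines a $K$-embedding $\iota_t:\F\to\M$.

On $\{|E|<|a|\}$ we have $|T|=r$. So $T^\nu$ stays in a fixed affinoid subset of $\G_m^s$. Therefore $x(T)$ is a point of $G(\cB)$ lifting $P$, and $\lim x(t_i)=\iota_tP$.

Choose $\delta\in K$ with $|\delta/\Delta|$ bounded above and below, and put $w=E/\delta$. Then $\partial w\in\cB$ has a non-zero image $\xi\in\F$. For $\omega\in W$ defined over $K$, write
$$\Lambda=\omega(\log x(T))=\sum R_jw^j,\qquad R_j=r_j\delta^j.$$
By Lemma \ref{expand}(1), each $R_j$ lies in $\cB$. By Lemma \ref{expand}(2), $\sup_{j>J}|R_j|_r\,c^j\to0$ for every fixed $c$. Regarding $w$ now as an indeterminate, we obtain a polynomial
$$H_\omega=\sum\bar R_jw^j\in\F[w],\qquad H_\omega(0)=0.$$
These polynomials define $H\in W^\vee\otimes\F[w]$. Whenever $E(t)=O(\Delta)$, we have
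\begin{equation}\label{value}
\lim\log_Wx(t)=(\iota_tH)(\lim w(t)).
\end{equation}

Extend $\partial$ to $\F[w]$ by $\partial w=\xi$. We claim that
\begin{equation}\label{deriv}
\partial H_\omega=\omega(\partial P)\in\F,
\end{equation}
where $\partial P$ is viewed in the Lie algebra. Indeed, $E$-adically,
$$\partial\Lambda=\sum_j\bigl(\partial R_j+(j+1)R_{j+1}\partial w\bigr)w^j.$$
The left side lies in $\cB$ and has image $\omega(\partial P)$. So it is enough to show that an $E$-adic relation $\sum b_jw^j=0$ with $b_j\in\cB$ forces every $\bar b_j$ to vanish. Such a relation gives $b_0(\pi)=0$. Hence $b_0=Eb=w\cdot\delta b$ with $b\in\cB$, and $\delta b$ has image $0$. Absorb $\delta b$ into $b_1$, divide by $w$, and repeat.

\step4 Let $\cF$ be an algebraic closure of $\F(w)$, and let $C\supset k$ be the field of constants of $\partial$ in $\cF$. The derivation $\partial$ commutes with $d/dw$. So by \eqref{deriv}, the derivatives $H_\omega^{(j)}$, $j\ge1$, lie in $C$. Taylor's formula and $H_\omega(0)=0$ give
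$$H_\omega=-\sum_{j\ge1}H_\omega^{(j)}\,(-w)^j/j!\ \in C[w].$$

The closed forms $\theta_j=\eta_j-dH_{\omega_j}\in\Omega^1_{\cF/C}$ vanish on $\partial$. By \eqref{rel}, $\theta_0-\sum f_j\theta_j$ is a multiple of $dw$. It vanishes on $\partial$, so it is zero. By Lemma \ref{ax}(2), the vector $(1,-f_1,\ldots,-f_d)$ lies in the $\cF$-span of those $c\in C^{d+1}$ for which $\sum c_j\eta_j$ is exact over $C$. By Lemma \ref{exact}(1), this span is defined over $k$. Since the entries of our vector are linearly independent over $k$, the span is everything.

Thus all of $W$ is exact on the Zariski closure $Z$ of $P$ over $C$. Apply Lemma \ref{exact}(2). The form $\omega_j|_{G_Z}$ is the differential of an additive character, and by Step 1 the common kernel of these characters is finite. So $G_Z\subset U$, and $\partial P$ takes values in $U$.

An element of $\F[[w]]$ which is killed by $\partial$ and has no constant term is zero: look at its lowest term. By \eqref{deriv}, it follows that $H$ takes values in $U$, and that the point $P-H\in G(\F[w])$ has derivative zero. Apply the same remark to the local equations of $Y$, evaluated at $P-H$. We obtain
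\begin{equation}\label{onY}
P-H\in Y(\F[w]).
\end{equation}

Choose a $K$-linear projection $\mathrm{pr}:W^\vee\to U$, and put
$$z(T)=x(T)-\mathrm{pr}(\log_Wx(T))-x.$$
By \eqref{value} and \eqref{onY}, every family $t$ with $E(t)=O(\Delta)$ satisfies
$$\log_Wz(t)\to0,\qquad P+\lim z(t)\in Y(\M).$$

Since $\Delta\to0$, we have $e>1$. Let $\pi'\ne\pi$ be a root of $E$ nearest to $\pi$, and let $D$ be the disc $|T-\pi|\le|\pi'-\pi|$. On $D$ we have $|E(T)|\le|E'(\pi)|\,|T-\pi|\le|\Delta|$. So $z$ is an analytic map from $D$ to $G$.

Now $\|z(\pi)\|\to0$. On the other hand, $x(\pi')$ is a conjugate of $x$ different from $x$, and its $\log_W$ tends to $0$. So $\|z(\pi')\|>\rho$, by \eqref{separated}. As $D$ is connected, some $t\in D$ has $\|z(t)\|=\rho$. This contradicts \eqref{isolated}. Hence $F$ has bounded different.

\step5 For a family $\sigma$ in $\Gamma$, the point $\sigma P$ is generic in $Y$, and $V_\sigma=(\sigma P)^*W$ lies in $\cN$. Let $\Sigma$ be a set of such families. We claim that \emph{if the defects of finite sums of the $V_\sigma$, $\sigma\in\Sigma$, are bounded, then $\{\sigma P:\sigma\in\Sigma\}$ is finite}.

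Choose a finite sum $V$ of maximal defect. For $\sigma\in\Sigma$, the kernel of $(V+V_\sigma)\otimes\M\to\Omega$ lies in $V\otimes\M$. This kernel contains the relation \eqref{rel} at $\sigma P$, whose coefficients are linearly independent over $k$. Hence $V_\sigma\subset V$. Lemma \ref{finite} now proves the claim.

First let $\Sigma$ consist of all families in the wild inertia group. By Lemma \ref{model}, $\sigma x-x\in\hat G$ for $\sigma\in\Sigma$. Apply Lemma \ref{bounded} to the point
$$(\sigma_1x-x,\ldots,\sigma_nx-x)\in G^n,$$
where $\sigma_1,\ldots,\sigma_n\in\Sigma$. We obtain a free subspace of codimension at most $d+1$ in $V_1+\sum V_{\sigma_j}$. So the claim applies. By \eqref{separated}, the orbit of $x_i$ under wild inertia has bounded size.

Next let $\sigma$ be a family of Frobenius lifts. Lemma \ref{model} gives $(\sigma-1)x\in\cG(O_{\C_p})$. Therefore $\sigma^jQ(\sigma)(\sigma-1)x\in\hat G$ for all $j$. Apply Lemma \ref{bounded} to finitely many consecutive such points. We find that $\df(V_1+V_\sigma+\cdots+V_{\sigma^n})\le(d+1)(\deg Q+1)$ for all $n$. So $\sigma^mP=P$ for some $m\ge1$. By \eqref{separated}, $\sigma_i^mx_i=x_i$ for almost all $i$.

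\step6 Apply the last conclusion to Frobenius lifts $\sigma_i$ for which the orbit of $x_i$ is longest. With $N=m!$, we find that $\sigma^N$ fixes $F_i$ for \emph{every} Frobenius lift $\sigma$. So the residue degree of $F_i/K$ divides $N$.

For $\gamma$ in the inertia group, $(\gamma\sigma)^N\sigma^{-N}$ also fixes $F_i$. Its image in tame inertia is $\gamma^{1+q+\cdots+q^{N-1}}$. So the tame ramification index is at most $q^N$. The wild ramification index was bounded in Step 5.

There are only finitely many extensions of $K$ of bounded degree. Hence almost all $F_i$ are equal to one locally compact field, and $P\in G(k)$. This contradicts $d\ge1$.

\medskip
Steps 1--6 prove the following.

\begin{theorem}\label{free}
Let $X$ be a smooth variety and $P\in X(\M)$ a generic point. Linearly independent integrals on $X$ which vanish at $P$ have differentials which are linearly independent over $k(X)$. In particular, there are at most $\dim X$ of them.
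\end{theorem}

\section{Common zeros}

A Zariski dense family of zeros may have a limit which is not generic, or which lies on the polar divisor. We now deal with this.

\begin{theorem}\label{main}
Let $\bar X$ be a smooth variety of dimension $d$, let $D\subset\bar X$ be a simple normal crossings divisor, possibly empty, and put $X=\bar X\setminus D$. Let $I_0,\ldots,I_d$ be linearly independent integrals on $X$ whose differentials have at most logarithmic poles along $D$. Then, for every bounded $B\subset\bar X(\C_p)$, the set
$$\{x\in B\cap X(\C_p):\ I_0(x)=\cdots=I_d(x)=0\}$$
lies in a proper closed subset of $X$ defined over $k$.
\end{theorem}

The case $D=\emptyset$ covers arbitrary closed forms on bounded sets. The case of proper $\bar X$ covers differentials of the first and third kind on all of $X(\C_p)$.

\begin{proof}
Let $W$ be the span of the $I_j$, and suppose that the set is dense. Take it as the index set, with an ultrafilter containing the complement of every proper closed subset. We get a family $y\in\bar X(\cO)$ of exact zeros, which embeds $k(X)$ in $\Frac\cO$. Let $v$ be the induced valuation on $k(X)$, and let $P\in\bar X(\M)$ be the limit of $y$.

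Let $s_1,\ldots,s_m$ be local equations of the components of $D$ through $P$. We may assume that the $v(s_j)$ are linearly independent over $\Q$. Indeed, by Perron's algorithm \cite{Za}, the ordered group which they generate has a basis of positive elements in which every $v(s_j)$ has non-negative coordinates. Lift this basis to monomials in the $s_j$, and complete it to a basis of all monomials by monomials of value $0$. This gives a birational monomial map $\A^{m'}\times\G_m^{m-m'}\to\A^m$. Replace $\bar X$, near $P$, by its pull-back along this map. The new variety is smooth, the poles remain logarithmic, and $y$ lifts.

The residues of a closed logarithmic form are constants. Let $W_0\subset W$ be the subspace on which the $m$ residues vanish. Elements of $W_0$ extend to integrals near $P$ and vanish at $P$. Let $Y$ be the Zariski closure of $P$, and let $W_1\subset W_0$ consist of the integrals which are identically zero on the smooth locus of $Y$ near $P$. Using Theorem \ref{free} on $Y$, we have
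\begin{equation}\label{count}
\dim W/W_0\le m,\qquad\dim W_0/W_1\le\dim Y.
\end{equation}

Work over $K$ and shrink $\bar X$ to an affine neighbourhood of $P$. Choose \'etale coordinates $(t,u)$ in which $Y$ is given by $u=0$. Taylor expansion in $u$ identifies the completed local ring of $\bar X$ along $Y$ with $R=K(Y)[[u]]$. Each $I\in W_1$ defined over $K$ has a Taylor series $\hat I\in(u)R$, with $d\hat I=dI$.

By Hensel's lemma there is a family $y'\in Y(\cO)$ with limit $P$ and $t(y')=t(y)$. Let $Y'$ be a $K$-affinoid domain in $Y$ containing almost all $y'_i$. For small $\varepsilon$, the Taylor series of the regular functions on $\bar X$, and the series $\hat I$, lie in the affinoid algebra $A$ of $Y'\times\{|u|\le\varepsilon\}$. For $\hat I$ this holds because $\log$ is given by a convergent series near $0$. Evaluation at $(y',u(y))$ is a homomorphism $A\to\cO$. It extends $y$, and sends $\hat I$ to $I(y)-I(y')=0$.

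Let $\mathfrak p\subset A$ be the preimage of the maximal ideal of $\cO$. Since $P$ is generic in $Y$, there is a local homomorphism $R\to\hat A_{\mathfrak p}$. The ring $\cO\otimes_{A_{\mathfrak p}}\hat A_{\mathfrak p}$ is faithfully flat over $\cO$. By going down, it maps to a valuation ring $\cO'$ dominating $\cO$. The resulting map $\hat A_{\mathfrak p}\to\cO'$ is local.

Let $S$ be the image of $R$ in $\cO'$. It is a complete local domain with residue field $K(Y)$, in which all the $\hat I$ vanish. It contains the local ring of $\bar X$ along $Y$ as a dense subring. It is dominated by a valuation of rational rank at least $m$, so $\dim S\ge m$ by Abhyankar's inequality \cite{Ab}. Lemma \ref{formal} gives
$$\dim W_1\le d-\dim Y-m.$$
Together with \eqref{count}, this gives $\dim W\le d$, a contradiction.
\end{proof}

\section{Analytic subgroups and other applications}

Let $G$ be a semiabelian variety and $V\subset\Lie(G)$ a $k$-subspace. Consider the $p$-adic analytic subgroup
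$$H_V=\{x\in G(\C_p):\ \log x\in V\otimes\C_p\}.$$

\begin{corollary}
Let $X\subset G$ be a closed subvariety, and let $Y$ be a component of the Zariski closure of $X(\C_p)\cap H_V$. If $G_Y$ is the subgroup generated by $Y-Y$, then
$$\dim Y\ge\dim G_Y-\dim(V\cap\Lie(G_Y)).$$
In particular, if $X-X$ generates $G$ and $\dim X+\dim V<\dim G$, then $X(\C_p)\cap H_V$ is not Zariski dense in $X$.
\end{corollary}

\begin{proof}
Invariant forms on $G$ pull back to logarithmic forms on a normal crossings compactification of a resolution of $Y$. Such a form vanishes on $Y$ if and only if it vanishes on $G_Y$. Apply Theorem \ref{main} to the integrals of the forms annihilating $V$.
\end{proof}

For $V=0$ every $Y$ is a coset, and we recover the Manin--Mumford theorem over $k$. If $V$ is spanned by the logarithms of a Mordell--Weil group, the corollary says that Chabauty's dimension condition gives non-density of the whole Chabauty locus over $\C_p$.

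\begin{corollary}\label{schanuel}
Let $G$ be a connected commutative group with no non-zero homomorphism to $\G_a$. Let $Z\subset G\times\Lie(G)$ be a subvariety with $\dim Z<\dim G$. Then the points $x\in G(\C_p)$ for which $(x,\log x)$ lies in a given bounded subset of $Z(\C_p)$ belong to finitely many cosets of proper algebraic subgroups. If $G$ is semiabelian, it suffices that $(x,\log x)\in Z(\C_p)$ and that $\log x$ lie in a given bounded set.
\end{corollary}

\begin{proof}
Let $Y$ be a component of the Zariski closure of these pairs $(x,\ell)$. If its projection to $G$ lies in no proper coset, Lemma \ref{exact}(2) shows that the integrals $\omega(\log x)-\omega(\ell)$ span a space of dimension $\dim G$ on $Y$. Theorem \ref{main}, applied to a resolution of $Y$, excludes this. In the semiabelian case, apply the theorem to a normal crossings partial compactification of the resolution which is proper over $\Lie(G)$.
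\end{proof}

\begin{corollary}
Let $X$, $B$ and $I_0,\ldots,I_d$ be as in Theorem \ref{main}, with the $dI_j$ linearly independent over $k$. Embed $X$ in a projective space. There is an $N$ such that every fibre of
$$(I_0,\ldots,I_d):B\cap X(\C_p)\to\C_p^{d+1}$$
lies in a hypersurface over $\C_p$ of degree at most $N$ which does not contain $X$.
\end{corollary}

\begin{proof}
We use fibred powers, as in \cite{CHM}. On $X^{d+2}$, the $(d+1)^2$ integrals $I_j(x_l)-I_j(x_1)$, $l\ge2$, are independent, and $(d+1)^2>d(d+2)$. So one multihomogeneous form, non-zero on $X^{d+2}$, vanishes on the $(d+2)$-nd power of every fibre. Substitute points of a given fibre for as many initial variables as possible without making the form vanish identically. A general choice of the variables after the next one then gives the hypersurface.
\end{proof}

\begin{corollary}\label{tv}
Let $X\subset\A^n$ be a smooth closed subvariety, $B\subset X(\C_p)$ a bounded set, and $I_1,\ldots,I_m$ any integrals on $X$. For each $\varepsilon>0$ there is a $\delta>0$ such that every $x\in B$ with $\max|I_j(x)|<\delta$ lies within $\varepsilon$ of a common zero of the $I_j$.
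\end{corollary}

\begin{proof}
Otherwise there is a family $x_i\in B$, at distance at least $\varepsilon$ from all common zeros, with $I_j(x_i)\to0$. Let $P$ be its limit, and $Y$ the Zariski closure of $P$. Choose a family $y_i$ in the smooth locus of $Y$ with limit $P$. Take a basis of the span of the $I_j|_Y$. In \'etale coordinates, its Taylor series at $y_i$ are uniformly bounded on a ball of fixed radius. By Theorem \ref{free}, a maximal minor of the Jacobian at $y_i$ stays away from $0$. Newton's method gives a common zero whose distance from $y_i$, and so from $x_i$, tends to $0$.
\end{proof}

Take for the $I_j$ the components of $\log$ together with the equations of a subvariety, on affine charts of a semiabelian variety. Corollary \ref{tv} then recovers Scanlon's theorem \cite{Sc} on the Tate--Voloch conjecture over $k$.

\medskip\noindent{\bf Remarks.} 1. The number $d+1$ in Theorem \ref{main} is optimal. The $d$ components of the logarithm of a $d$-dimensional abelian variety vanish at all torsion points.

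2. Corollary \ref{schanuel} is unconditional and allows all branches of the exponential. For tori, on the disc of convergence, Eterovi\'c and Vermeulen \cite{EV} derive a version with subgroups in place of cosets from the $p$-adic Schanuel conjecture. Bleybel \cite{Bl} treats that disc for large $p$, and reports that OpenAI has announced a proof of the conjecture. We do not use these results, and ours says nothing about the transcendence of an individual logarithm.

3. Two restrictions remain. The varieties and forms must be defined over $\overline\Q_p$, because the proof uses the Galois group. Also, for forms with poles of order at least two, we do not control zeros which approach those poles. We do not know whether Theorem \ref{main} holds there without a boundedness condition.

\end{document}
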